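\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{remark}
\newtheorem{setup}[theorem]{}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ses}{\operatorname{ses}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Primitive maps of bounded dynamical degree]{Primitive automorphisms and
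rational maps of bounded dynamical degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $g$ be an automorphism, or more generally a dominant rational self-map, of an
$n$-dimensional complex projective variety $X$, and suppose that $g$ preserves no fibration.
We show that either $g$ preserves a rational pluricanonical form up to a scalar, or
$X$ is rationally connected and $(X,g)$ is birational to a member of a bounded family
which depends only on $n$ and on a bound for the first dynamical degree of $g$.
The same holds for finitely generated groups and semigroups.
For maps without such a form, this extends to all dimensions a theorem of Blanc and Cantat
on plane Cremona transformations.
\end{abstract}

\maketitle

\section{Introduction}

All varieties are irreducible and defined over $\C$.
Let $X$ be a projective variety of dimension $n \ge 2$, let $H$ be an ample divisor,
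and let $S$ be a finite set of dominant rational self-maps of $X$.
Write $S^k$ for the set of words of length $k$ in $S$, viewed as self-maps.
The {\it first dynamical degree} of $S$ is
$$d_1(S) := \limsup_{k \to \infty} \ \max_{h \in S^k} \ (h^*H \cdot H^{n-1})^{1/k}.$$
It depends neither on $H$ nor on the birational model of $X$.
If $S$ consists of one automorphism $g$ of a projective manifold, it is the
spectral radius of $g^*$ on the N\'eron-Severi space, and it exceeds $1$ exactly when
$g$ has positive entropy.

The set $S$ is {\it primitive} if there is no dominant rational map $X \dashrightarrow B$
with $0 < \dim B < n$ along which every $g \in S$ descends.
An {\it eigenform} of $S$ is a nonzero rational section $\omega$ of $K_X^{\otimes a}$,
for some $a \ge 1$, such that $g^*\omega \in \C^* \omega$ for all $g \in S$.

The structure theorems for automorphism groups of positive entropy mostly concern varieties
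on which an eigenform exists. Thus in \cite{Z1}, which builds on \cite{DS} and \cite{Z-Tits},
the variety is assumed to be minimal; it is shown that $K_X \sim_{\Q} 0$, and then that $X$ is a torus
quotient. Rationally connected varieties need additional hypotheses (cf.~\cite{Z2}).
They may carry automorphisms of positive entropy with no invariant hypersurface, and hence
no eigenform, already in dimension two \cite{BK}.
For the plane, Blanc and Cantat found that the dynamical degree nevertheless controls
the map up to conjugacy:

\begin{theorem}[cf.~\cite{BC}] \label{ThBC}
A birational self-map $g$ of $\PP^2$ with $d_1(g) > 1$ is birationally conjugate to a map
whose degree is bounded by an explicit function of $d_1(g)$.
\end{theorem}

Their proof uses the Noether inequality and the action on an infinite-dimensional
hyperbolic space. In higher dimension one has to bound the variety as well as the map, since rationally
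connected varieties are not birationally bounded. Our main result bounds both.

\begin{theorem} \label{ThA}
Given $n \ge 2$, $s \ge 1$ and $\Lambda \ge 1$, there is a constant $C = C(n,s,\Lambda)$ as follows.
Let $X$ be an $n$-dimensional projective variety and $S$ a primitive set of at most $s$
dominant rational self-maps of $X$ with $d_1(S) \le \Lambda$.
Assume that $S$ has no eigenform. Then:
\begin{itemize}
\item[(1)] $X$ is rationally connected.
\item[(2)] $X$ is birational to a subvariety $X_0 \subseteq \PP^N$ with $N \le C$ and $\deg X_0 \le C$.
\item[(3)] The birational map in $(2)$ can be chosen so that the graph of every $g \in S$
has degree at most $C$ in $\PP^N \times \PP^N$.
\end{itemize}
So, up to birational conjugacy, all such $(X,S)$ occur in finitely many algebraic families.
\end{theorem}

The case we have in mind is that of automorphisms and pseudo-automorphisms (birational
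self-maps which are isomorphisms in codimension one). There the eigenform condition is a condition on $K_X$.

\begin{corollary} \label{CorA}
Let $g$ be a primitive automorphism or pseudo-automorphism of a projective manifold $X$ of
dimension $n \ge 2$, with $d_1(g) \le \Lambda$. Then at least one of the following holds.
\begin{itemize}
\item[(1)] A positive multiple of $K_X$ is linearly equivalent to an integral combination
of $g$-periodic prime divisors.
\item[(2)] $X$ is rationally connected, and $(X,g)$ is birational to a member of a bounded family
which depends only on $n$ and $\Lambda$.
\end{itemize}
In particular, $(2)$ holds if $g$ has no periodic hypersurface and $K_X$ is not torsion.
\end{corollary}

We know of no earlier bound of this kind for automorphisms in dimension at least three.
No minimality, rank or hyperbolicity condition is imposed, and the bound does not
involve the Picard number.

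The proof starts from a nef and big class $L$ on a model of $X$ such that $\kappa L - g^*L$ is
pseudo-effective for all $g \in S$, with $\kappa$ depending only on $s$ and $\Lambda$.
We scale $L$ so that $K_X + L$ is just big, and let $P$ be the positive part of $K_X + 2L$.

The {\it first step} shows that curves of small $P$-degree generate an invariant fibration.
By primitivity, $X$ is then connected by rational curves of bounded $P$-degree, and $P^n$ is bounded above.
The tool is the differentiation argument of Ein, K\"uchle and Lazarsfeld \cite{EKL};
for its use in producing fibrations, see \cite{HK}, and compare \cite{AI} and \cite{UI}.

The {\it second step} is Theorem \ref{ThB}: if $P^n$ is too small, then an eigenform exists.
It rests on a Wronskian on a $\PP^1$-bundle over $X \times X$.
This device comes from the recent work on canonical nonvanishing: see \cite{OAI} and,
for the version with ordinary jets, \cite{LA} and \cite[\S 7]{Sur}.
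Lemma \ref{wronskian} adapts it to the case where $K_X$ need not be pseudo-effective.
We give a full proof and use no result of those papers.
The eigenform is then read off from an invariant fibration of the bundle.

The {\it third step} is Theorem \ref{ThC}. The denominators of $P$ are not controlled, so
two-sided bounds on $P^n$ do not yet give a bounded linear system. We find one by descending a
tower of Mori fibrations. Such towers, and the way we pass between a fibration and its base,
follow \cite{Ji}, \cite{DCS}, \cite{Bi2} and \cite{Bi3}; Birkar's boundedness theorems are
essential here.

\begin{remark} \label{rThA}
$ $
\begin{itemize}
\item[(1)] Primitivity is needed. If $g$ has no eigenform on $X$, then $g \times \mathrm{id}$ has none
on $X \times B$, where $B$ is a curve of any genus.
\item[(2)] Some hypothesis on eigenforms is needed too. A translation of infinite order on a
simple abelian variety of dimension $n \ge 2$ is primitive with $d_1 = 1$, and these
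varieties are not birationally bounded.
\item[(3)] Theorem \ref{ThA} says nothing about maps with an eigenform, such as monomial maps
and polynomial automorphisms, and its constant is not explicit.
So for $n = 2$ it does not recover all of Theorem \ref{ThBC}.
\end{itemize}
\end{remark}

We have not been able to settle the following.

\begin{question}
For rationally connected $X$, does Theorem $\ref{ThA}$ remain true when $S$ has an eigenform?
\end{question}

\section{Proof of Theorems}

Theorem \ref{ThA} will be deduced from the next two results.
Their notation is explained in \ref{conv} and \ref{curves}.

\begin{theorem} \label{ThB}
Given $n \ge 2$ and $\kappa \ge 1$, there is a constant $c > 0$ as follows.
Let $S$ be a finite primitive set of dominant rational self-maps of an $n$-dimensional
projective manifold $X$, with no eigenform. Let $L$ be a semiample and big $\Q$-divisor such that
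$K_X + L$ is big and $g^*L \le \kappa L$ for all $g \in S$. Then $\vol(K_X + 2L) \ge c$.
\end{theorem}

The second result involves no dynamics.

\begin{theorem} \label{ThC}
Given $n \ge 1$ and $c, d > 0$, there is a constant $C$ as follows.
Let $P$ be a nef class on an $n$-dimensional projective variety $X$ such that $P^n \ge c$ and
$(X,P)$ is $d$-connected. Then $[\varphi] \le CP$ for some non-constant $\varphi \in \C(X)$.
\end{theorem}

\begin{setup} {\bf Classes} \label{conv}

A {\it model} of $X$ is a projective manifold with a birational map to $X$.
A {\it class} on $X$ is the numerical class of a $\Q$-divisor on some model, identified with its
pullbacks to higher models. Nefness, bigness, volume, intersection numbers and pullback by
dominant rational maps make sense for classes. We write $A \le B$ if $B - A$ is pseudo-effective.
Canonical divisors of different models give different classes, so we always specify the model.
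For $A$ nef and $B$ nef and big, Siu's inequality \cite[Theorem 2.2.15]{La} says
\begin{equation} \label{siu}
A \le n \, \frac{A \cdot B^{n-1}}{B^n} \, B, \qquad n = \dim X.
\end{equation}

A nonzero finite-dimensional subspace $U \subset \C(X)$ defines a rational map to a projective space.
Let $[U]$ be the pullback of the hyperplane class. It is nef, we have
$[UU'] = [U] + [U']$, and $U \subseteq U'$ implies $[U] \le [U']$.
Put $[\varphi] := [\C + \C\varphi]$. For a divisor $D$, let $\cL(D)$ be $H^0(\OO(D))$
viewed inside $\C(X)$.

Let $\sigma$ be the blowup of a very general point of a model, with exceptional divisor $E$.
The {\it Seshadri constant} $\ses(A)$ of a nef class $A$ is the largest $t$ for which $\sigma^*A - tE$ is nef.
The {\it width} $\tau(A)$ of a pseudo-effective class is the largest $t$ for which it is pseudo-effective.
For big $A$, the width is the supremum of the multiplicities at that point of the effective
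$\Q$-divisors $\Q$-linearly equivalent to $A$.
The width is homogeneous and monotone, and $\tau(A + H) \to \tau(A)$ as the ample class $H$ is scaled to $0$.
Also $\tau(A) \le \tau(\pi^*A)$ for a dominant map $\pi$, and $\vol(A) \le \tau(A)^n$.
For nef and big $A$ we have
\begin{equation} \label{mink}
A^e \cdot F \ge \ses(A)^e, \qquad A^n \le n! \, \ses(A) \, \tau(A)^{n-1},
\end{equation}
where $F$ is any $e$-dimensional subvariety through a very general point
(cf.~\cite[Proposition 5.1.9]{La} and \cite[Theorem 3.6]{AI}).
\end{setup}

\begin{setup} {\bf Curves and fibrations} \label{curves}

By a {\it family} on a projective variety $Y$ we mean an irreducible algebraic family of
pointed integral curves $(R,y)$ whose marked points dominate $Y$.
Its {\it slope} with respect to a nef class $A$ is $(A \cdot R)/\mult_y R$, for a general member.
Strict transform does not change the slope, and pseudo-effective classes are non-negative on
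a general member. A covering family of curves, marked at a general point, is a family of slope $A \cdot R$.

For a collection $\cR$ of families, let $\K(\cR) \subseteq \C(Y)$ be the field of functions which are
constant on the general member of every family in $\cR$. It is algebraically closed in $\C(Y)$,
so it defines a rational fibration with irreducible general fibres.
We write $\K_r$ when $\cR$ consists of all families of slope at most $r$, and
$\K_r^{\rm rat}$ when it consists of all covering families of rational curves with $A \cdot R \le r$.
The pair $(Y,A)$ is {\it $d$-connected} if $\K_d^{\rm rat} = \C$.
If $r > \ses(A)$, then $\K_r \ne \C(Y)$, because curves lie in countably many algebraic families.

We recall two facts for a projective manifold $X$ of dimension $n$.
A class which is not pseudo-effective is negative on some covering family of curves \cite{BDPP}.
If $\Gamma$ is a curve with $K_X \cdot \Gamma < 0$ and $A$ is nef, then each point of $\Gamma$ lies on
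a rational curve $R$ with
\begin{equation} \label{MM}
A \cdot R \le 2n \, \frac{A \cdot \Gamma}{-K_X \cdot \Gamma}
\end{equation}
(Miyaoka-Mori; cf.~\cite[Theorem II.5.8]{Ko}).
\end{setup}

\begin{lemma} \label{chain}
Let $A$ be a nef and big class on $Y$ and $\cR$ a non-empty collection of families of slope at most $r$.
Then a very general fibre $F$ of the fibration defined by $\K(\cR)$ satisfies
$\tau(A|_F) \le r \dim F$.
\end{lemma}

\begin{proof}
Finitely many families already define $\K := \K(\cR)$, so we may take $\cR$ finite.
On the geometric generic fibre each of them splits into conjugate families.
The functions constant on all of these form a Galois-stable field containing $\overline{\K}$.
Its field of invariants is $\K$, so it equals $\overline{\K}$.
A very general fibre is isomorphic to the geometric generic one via an isomorphism $\C \cong \overline{\K}$.
Hence we may assume that $\K = \C$, that $F = Y$ is smooth of dimension $e$, and that $A$ is a $\Q$-divisor on $Y$.

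Suppose that $\tau(A) > er$. Then there are $k > 0$, an affine open $T \subseteq Y$, and a
nonzero section $u$ of $p_1^*\OO(kA)$ on $Y \times T$ of multiplicity greater than $ker$ along the diagonal.
We claim that every irreducible closed $Z \subsetneq Y \times T$ which dominates both factors lies in
an irreducible closed $Z' \ne Z$ with
$$\mult_{Z'} u \ge \mult_Z u - kr.$$
Applying this at most $e$ times, starting from the diagonal, gives $u = 0$, a contradiction.

To prove the claim, send a general $y \in Y$ to the closure of the fibre $Z_y \subset T$.
This rational map to a Chow variety is not constant, as $Z$ dominates $T$ and $Z \ne Y \times T$.
So it is not constant on the general member $(R,y)$ of some family in $\cR$.
For general $y' \in R$, the cycles $Z_y$ and $Z_{y'}$ are distinct and have the same dimension and degree.
Thus $R \times \{t\} \not\subset Z$ for some $t \in Z_y$.
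Shrink the parameter space of the family so that it is flat over $Y$.
Then the space of triples $(R,y,t)$ with $(y,t) \in Z$ has an irreducible component
which dominates both the parameter space and $Z$, and whose general member
has $R \times \{t\} \not\subset Z$. Let $Z'$ be the closure of the union of these curves $R \times \{t\}$.

Put $\mu = \mult_Z u$ and $\mu' = \mult_{Z'} u$. As $Z'$ dominates $Y$, some differential operator
$\partial$ on $T$ of order at most $\mu'$ has $\partial u|_{Z'} \ne 0$ (cf.~\cite[\S 2]{EKL}).
Now $\partial u$ is again a section of $p_1^*\OO(kA)$, of multiplicity at least $\mu - \mu'$ along $Z$.
Restriction to a general $R \times \{t\}$ gives $kA \cdot R \ge (\mu - \mu') \mult_y R$.
So $\mu - \mu' \le kr$.
\end{proof}

\begin{lemma} \label{invariant}
Let $A$ be a nef and big class on an $e$-dimensional variety $Y$, let $\kappa \ge 1$,
and let $G$ be any set of dominant rational self-maps with $g^*A \le \kappa A$ for all $g \in G$.
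\begin{itemize}
\item[(1)] For each $r > 0$ there is $r' \in [r, \kappa^e r]$ such that $g^*\K_{r'} \subseteq \K_{r'}$
for all $g \in G$. The same is true for the fields $\K^{\rm rat}_r$.
\item[(2)] If $G$ is primitive, then $\tau(A) \le e \kappa^e \ses(A)$.
\item[(3)] If $G$ is primitive and $Y$ has a covering family of rational curves with $A \cdot R \le r$,
then $(Y,A)$ is $\kappa^e r$-connected.
\end{itemize}
\end{lemma}

\begin{proof}
Let $(R,y)$ be a general member of a family. Since $g$ is \'etale at $y$, we have
$\mult_{g(y)} g(R) \ge \mult_y R$, while $A \cdot g(R) \le g^*A \cdot R \le \kappa A \cdot R$.
Hence $g^*\K_{\kappa r} \subseteq \K_r$.
Comparing transcendence degrees, we find two equal consecutive terms in
$\K_r \supseteq \K_{\kappa r} \supseteq \dots \supseteq \K_{\kappa^{e+1} r}$.
The argument for rational curves is the same, so (1) holds.
If $G$ is primitive and $r > \ses(A)$, then $\K_{r'} = \C$, and Lemma \ref{chain} gives (2).
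Likewise $\K^{\rm rat}_{r'} = \C$ in (3).
\end{proof}

We shall count sections twice by means of the following valuation.
For a big class $D$ and an ample $\Q$-divisor $Q$ on a projective manifold of dimension $k \ge 1$, put
$$v_Q(D) := (D \cdot Q^{k-1})^k / (Q^k)^{k-1}.$$
By Fujita approximation and the orthogonality estimate \cite[Theorem 4.1]{BDPP},
$v_Q(D)$ is as close to $\vol(D)$ as we wish, for a suitable $Q$ on a suitable model.

\begin{lemma} \label{valuation}
Let $Z$ be a $k$-dimensional projective manifold carrying $Q$ and $D$. Let $\Gamma$ be a smooth complete intersection
of $k-1$ members of a very ample multiple $|qQ|$, and let $o \in \Gamma$.
There is a divisorial valuation $\nu$, monomial in suitable coordinates at $o$, such that:
\begin{itemize}
\item[(1)] $\nu(u) \le \mu_{\max}(\cE|_\Gamma)$ for each nonzero section $u$ of a vector bundle $\cE$ on $Z$;
\item[(2)] the colength $\ell(t)$ of the ideal $\{\nu > t D \cdot \Gamma\}$ is asymptotic to
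$v_Q(D) \, t^k/k!$ as $t \to \infty$.
\end{itemize}
\end{lemma}

\begin{proof}
Give weight $e = qQ \cdot \Gamma = q^k Q^k$ to the $k-1$ equations of $\Gamma$, and weight $1$ to a last coordinate.
If $u$ has order $l$ along $\Gamma$, one of its leading coefficients is a nonzero section of $\cE(-lqQ)|_\Gamma$.
This section vanishes at $o$ to order at most $\mu_{\max}(\cE|_\Gamma) - le$, whence (1).
Counting monomials gives $\ell(t) \sim (t D \cdot \Gamma)^k / (k! \, e^{k-1})$, which is (2).
\end{proof}

{\it Paragraphs $\ref{positive}$ to $\ref{PfB}$ are devoted to Theorem $\ref{ThB}$, and we keep its hypotheses.}

\begin{setup} {\bf The positive part} \label{positive}

Fix a nonzero rational $n$-form $\omega_0$, and take $\dv \omega_0$ as the canonical divisor on every model.
Write $K = K_X$ and $M = K + 2L$.
The section ring of $M$ is finitely generated \cite{BCHM}, and it does not change when $X$ is replaced by a higher model.
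So we may assume that $M = P + E$, where $P$ is semiample and big, $E \ge 0$ is the fixed part,
and $E \cdot P^{n-1} = 0$. Put
$$\tau := \tau(P) = \tau(M).$$

Let $X'$ be a higher model and $N$ a nef class. Then
\begin{equation} \label{maximal}
N \le b(K_{X'} + 2L) \ \Longrightarrow \ N \le bP.
\end{equation}
Indeed, Nakayama's negative part is subadditive and vanishes on nef classes \cite[Chapter III]{Na}.
So the negative part of $b(K_{X'} + 2L) - N$ contains that of $b(K_{X'} + 2L)$.

Since $K + L$ is big, $K_{X'} + aL \le (a-1)(K_{X'} + 2L)$ for $a \ge 2$.
If $g \in S$ induces a morphism $X' \to X$, then $g^*P \le g^*M \le K_{X'} + 2\kappa L$.
Hence \eqref{maximal} and Lemma \ref{invariant}(2) give
\begin{equation} \label{isotropic}
g^*P \le 2\kappa P, \qquad \ses(P) \ge c_1 \tau, \qquad \text{where } c_1 := \frac{1}{n(2\kappa)^n}.
\end{equation}
As $\vol(M) = P^n \ge (c_1\tau)^n$, it is enough to bound $\tau$ from below.
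\end{setup}

\begin{setup} {\bf A bundle over $X \times X$} \label{bundle}

Let $Y^\circ \to X \times X$ be the $\C^*$-bundle whose fibre at $(x,y)$ consists of the linear isomorphisms
$\iota$ from the fibre of the canonical bundle at $x$ to its fibre at $y$. Let $Y \supset Y^\circ$ be the associated $\PP^1$-bundle,
with projections $p_1, p_2$ to $X$. The equation $\iota(\omega_0(x)) = z \, \omega_0(y)$ defines a rational function $z$, which
identifies $Y$ birationally with $X \times X \times \PP^1$.
For $g \in S$ write $g^*\omega_0 = J_g \omega_0$. It has the two lifts
$$g_1(x,y,z) = (g(x),\, y,\, J_g(x) z), \qquad g_2(x,y,z) = (x,\, g(y),\, J_g(y)^{-1} z).$$

For $U \subset \C(X)$ write $U(x) = p_1^*U$ and $U(y) = p_2^*U$.
Fix a sufficiently divisible $m_0$, and put $U_0 = \cL(2m_0L)$ and $U_1 = \cL(m_0M)$, so that $[U_1] = m_0P$. Define
$$V := z^{m_0} U_1(x) U_0(y) + U_0(x) U_1(y), \qquad \xi := \frac{[V]}{m_0}, \qquad A := \xi + p_1^*P + p_2^*P.$$
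The class $\xi$ is nef and has degree $1$ on a general fibre of $Y \to X \times X$. So $A$ is nef and big.
It is fixed by the scalings $z \mapsto \lambda z$, $\lambda \in \C^*$.
\end{setup}

\begin{lemma} \label{lift}
We have $g_i^*A \le 5\kappa A$ for $g \in S$ and $i = 1,2$.
\end{lemma}

\begin{proof}
The involution $(x,y,z) \mapsto (y,x,1/z)$ fixes $A$, so we may take $i = 1$. Put
$$U_0' = g^*U_0, \qquad U_1' = J_g^{m_0} g^*U_1, \qquad W = U_1'U_0 + U_1U_0'.$$
Then $g_1^*V = z^{m_0} U_1'(x) U_0(y) + U_0'(x) U_1(y)$, and so
$$U_0(x) \, U_1(x) \, g_1^*V \subseteq W(x) \, V.$$
Thus $g_1^*[V] \le [V] + p_1^*[W]$.
Let $X'$ be a model on which $g$ becomes a morphism. Pluricanonical forms pull back, so
$W \subseteq \cL(m_0(K_{X'} + 2L + 2g^*L))$.
By \eqref{maximal}, $[W] \le m_0(2\kappa+1)P$. Together with $g^*P \le 2\kappa P$ this gives
$g_1^*A \le (4\kappa+1)A$.
\end{proof}

\begin{lemma} \label{wronskian}
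Fix $\beta > 2$ with $\beta^n \ge 4^{n+2} \, 6^n (2n+1)!$. If $5\beta\tau \le 1$, then $\ses(A) \le \beta\tau$.
\end{lemma}

\begin{proof}
Put $M' = K + 4L$. For a multiple $m$ of $m_0$ let
$$\cV_m := \bigoplus_{a=0}^m z^a \, \cL(aK + mM')(x) \, \cL((m-a)K + mM')(y).$$
These are the spaces of sections of the powers of one line bundle on $Y$.
On $Y^\circ$, the elements of $\cV_m$ are regular sections of
$$\cN := p_1^*\OO(mM') \otimes p_2^*\OO(mK + mM'),$$
and the $a$-th summand has weight $a$ under scaling.
The space $V U_1(x) U_1(y)$ has class $m_0A$ and lies in $\cV_{m_0}$.
Hence, on a model which resolves this linear system, all sections of $mA$ lie in $\cV_m$.

Suppose that $\ses(A) > \beta\tau$. The Seshadri constant measures asymptotic separation of jets
(apply \cite[Theorem 5.1.17]{La} to the ample model of $A$).
So, for large $m$, the space $\cV_m$ generates the $k$-jets at a general point of $Y^\circ$,
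where $k := \lceil m\beta\tau \rceil$. Note that $4k \le m$. The bundle of $k$-jets has rank
$$\rho = \binom{k + 2n + 1}{2n+1} \ge \frac{k^{2n+1}}{(2n+1)!}.$$
Let $\Sigma \cong X$ be the submanifold of $Y^\circ$ formed by the identity maps over the diagonal.

\medskip
{\it Step 1. The sections of order at least $4k$ along $\Sigma$ have codimension at most $\rho/2$ in $\cV_m$.}

Choose an ample $Q$ so close to $P$ that $v_Q(M) < 2P^n \le 2\tau^n$.
Let $\Delta \sim_{\Q} L$ be a small multiple of a smooth divisor.
As $K + \Delta$ is pseudo-effective, every quotient of the orbifold cotangent bundle of $(X,\Delta)$
has non-negative degree against $Q^{n-1}$ \cite[Theorem 1.3]{CP}.
That bundle lives on a finite cover; it contains the pullback of $\Omega_X^1$, and its determinant is the pullback of $K + \Delta$.
So each subsheaf of $\Omega^1_X$ has degree at most $(K+L) \cdot Q^{n-1} \le M \cdot Q^{n-1}$.
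By \cite{MR}, a general complete intersection curve $\Gamma$ of high degree satisfies
$\mu_{\max}(\Omega^1_X|_\Gamma) \le M \cdot \Gamma$. Both $Q$ and $\Gamma$ are independent of $m$.

The bundle $\cN|_\Sigma$ has class $m(3K + 8L) \le 5mM$. For $l \le m$, the bundle
$\cE = \Sym^l \Omega^1_X \otimes \cN|_\Sigma$ therefore has $\mu_{\max}(\cE|_\Gamma) \le 6m M \cdot \Gamma$.
Lemma \ref{valuation} gives, for large $m$,
$$h^0(\cE) \le \ell(6m) \operatorname{rank} \cE \le 2(6m\tau)^n \operatorname{rank} \cE.$$
The conormal bundle of $\Sigma$ is an extension of $\OO_X$ by $\Omega^1_X$.
Its symmetric powers of degree less than $4k$ are filtered by bundles $\Sym^l\Omega_X^1$ with $l \le m$,
and their ranks add up to at most $(4k)^{n+1}$. So the codimension is at most
$$2(4k)^{n+1}(6m\tau)^n \le 2 \cdot 4^{n+1} \, 6^n \beta^{-n} k^{2n+1} \le \rho/2.$$

\medskip
{\it Step 2. The Wronskian.}

Choose weight vectors $u_1, \dots, u_\rho \in \cV_m$ whose $k$-jets are independent at a general point.
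The determinant $\mathcal{W}$ of these jets is a nonzero section of
$\cN^{\otimes \rho} \otimes K_{Y^\circ}^{\otimes e}$, where $0 \le e \le \rho k$.
It is homogeneous of some weight $b$ with $0 \le b \le \rho m$.
The relative form $dz/z$ identifies $K_{Y^\circ}$ equivariantly with $p_1^*K + p_2^*K$.
So $\mathcal{W}$ is given by a nonzero section $w$ of an exterior product of line bundles on $X \times X$, whose first factor has class
$$(b+e)K + \rho m M' \le 3\rho m M.$$
Here we used $0 \le b + e \le 2\rho m$ and the bigness of $K+L$.

By Step 1, after a constant change of basis at least $\rho/2$ of the $u_i$ have order at least $4k$ along $\Sigma$.
Their $k$-jets have order at least $3k$, so $\mathcal{W}$ has order at least $3k\rho/2$ along $\Sigma$.
Locally $\mathcal{W}$ is a unit times $w$. Hence $w$ has order at least $3k\rho/2$ along the diagonal.
Restricting $w$ to $X \times \{y\}$ for a very general $y$, we get
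$3k\rho/2 \le 3\rho m \tau$. This contradicts $k \ge m\beta\tau$, as $\beta > 2$.
\end{proof}

\begin{setup} {\bf Proof of Theorem \ref{ThB}} \label{PfB}
\end{setup}

We may assume that $5\beta\tau \le 1$. Apply Lemma \ref{invariant}(1) to $(Y,A)$ with $r = 2\beta\tau$,
taking for $G$ the maps $g_1, g_2$ $(g \in S)$ and all scalings.
By Lemmas \ref{lift} and \ref{wronskian}, we get a $G$-invariant fibration of $Y$
with positive-dimensional fibres. By Lemma \ref{chain}, its very general fibre $F$ satisfies
$$\tau(A|_F) \le C_1 \tau, \qquad C_1 := 2\beta(2n+1)(5\kappa)^{2n+1}.$$
Let $\cF$ be the distribution tangent to the fibres. All distributions are considered at general points.

Suppose first that $\cF$ contains $\partial/\partial z$. Then $F$ is birational to $F_0 \times \PP^1$, where
$F_0 \subseteq X \times X$ passes through a very general point. Put $e = \dim F_0$.
Projecting curves to the factors shows that $\ses(p_1^*P + p_2^*P) \ge \ses(P)$. So \eqref{mink} and \eqref{isotropic} give
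$$(C_1\tau)^{e+1} \ge A^{e+1} \cdot F \ge \xi \cdot (p_1^*P + p_2^*P)^e \cdot F
= (p_1^*P + p_2^*P)^e \cdot F_0 \ge (c_1\tau)^e.$$
This is a lower bound for $\tau$ in terms of $n$ and $\kappa$, as required.

Suppose now that $\cF$ does not contain $\partial/\partial z$. We shall construct an eigenform, contrary to the hypothesis.
Being invariant under scaling, $\cF$ projects isomorphically onto a nonzero distribution $\cE$ on $X \times X$.
It is invariant under all $g \times \mathrm{id}$ and $\mathrm{id} \times g$, and its leaves are the images of the fibres,
hence algebraic. Primitivity has two consequences: an $S$-invariant foliation on $X$ with algebraic leaves
is $0$ or $T_X$, and an $S$-invariant rational function is constant (here we use $n \ge 2$).

\medskip
{\it Case 1: $\cE$ meets $T_X \oplus 0$ or $0 \oplus T_X$ non-trivially.}
By symmetry, assume the former. For general $y$, the intersection is a nonzero $S$-invariant foliation with algebraic leaves
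on $X \times \{y\}$, so it is all of $T_X$.
Then $\cF$ induces on $X \times \{y\} \times \PP^1$ a foliation with algebraic leaves, which by scaling invariance has the form
$$dz/z - \theta = 0$$
for a rational $1$-form $\theta$ on $X$. A general leaf is generically finite over $X$, say of degree $a$.
If $\varphi \in \C(X)^*$ is the norm of the function $z$ on this leaf, then $a\theta = d\varphi/\varphi$.
Invariance under $g_1$ means that $dJ_g/J_g = g^*\theta - \theta$.
So $J_g^a$ is a constant multiple of $g^*\varphi/\varphi$, and $\omega_0^a/\varphi$ is an eigenform.

\medskip
{\it Case 2: both intersections are zero.}
Then $\cE_{(x,y)}$ is the graph of an isomorphism $\psi_{x,y} : E_1(x,y) \to E_2(x,y)$ between nonzero subspaces
of $T_xX$ and $T_yX$. Invariance under $\mathrm{id} \times g$ gives $E_1(x, g(y)) = E_1(x,y)$.
Hence $E_1$ does not depend on $y$. It is an $S$-invariant distribution on $X$, and
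the first projections of the leaves of $\cE$ are algebraic leaves for it. So $E_1 = T_X$, and
$\psi_{x,y}$ is an isomorphism $T_xX \to T_yX$.
Fix a general $y$. Invariance under $g \times \mathrm{id}$ gives $\psi_{g(x),y} \circ dg = \psi_{x,y}$.
The pullback under $\psi_{x,y}$ of a nonzero $n$-form on $T_yX$ is therefore an $S$-invariant rational $n$-form on $X$.
This proves Theorem \ref{ThB}.

\medskip
{\it We turn to Theorem $\ref{ThC}$. The notation of $\ref{positive}$ and $\ref{bundle}$ is no longer in force.}

\begin{setup} {\bf Mori fibrations} \label{mori}

Pairs are projective with rational boundary, and {\it $\epsilon$-lc} means that all log discrepancies are at least $\epsilon > 0$.
By an {\it $\epsilon$-fibration} $\pi : (X,\Delta) \to (Z,A)$ we mean a Mori fibre space $\pi : X \to Z$ such that
$(X,\Delta)$ is a $\Q$-factorial $\epsilon$-lc pair and $K_X + \Delta \sim_{\Q} \pi^*A$ with $A$ nef.
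Then $Z$ is $\Q$-factorial. When $Z$ is a point, volumes on $Z$ are $1$ and widths are $0$.
We use the following results, in which the constants depend only on $n = \dim X$ and $\epsilon$.

\begin{itemize}
\item[(a)] The volume of $\Delta|_F \sim_{\Q} -K_F$ on a general fibre $F$ is bounded \cite[Theorem 1.1]{Bi1}.
There is a rational $\eta \in (0,1)$ such that $(F, \Delta|_F + \eta G)$ is klt for every effective
$G \sim_{\Q} \Delta|_F$ (cf.~\cite{Bi1}, or \cite[Theorem 1.4]{Bi2} with base a point).

\item[(b)] Let $\Xi \ge 0$ be such that $(X,\Xi)$ is klt over the generic point of $Z$ and $K_X + \Xi \sim_{\Q} \pi^*A'$.
On each sufficiently high model $\mu : Z' \to Z$, the canonical bundle formula reads
$$\mu^*A' \sim_{\Q} K_{Z'} + B_{Z'} + M_{Z'},$$
where $B_{Z'}$ is the discriminant, $\mu_*B_{Z'} \ge 0$, and $M_{Z'}$ is nef \cite[Theorem 0.2]{Am}.
By the negativity lemma, $K_{Z'/Z} + B_{Z'}$ is effective. In particular $A - K_Z$ is pseudo-effective.

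\item[(c)] For $\Xi = \Delta$, the coefficients of all the $B_{Z'}$ are at most $1 - \delta$, for a constant
$\delta > 0$ \cite[Theorem 1.1]{Bi3}.
\end{itemize}
If $H$ is an ample $\Q$-divisor on $Z$, then $M_{Z'} + \mu^*H$ is nef and big. Write it as a general ample $\Q$-divisor
plus a small effective one, and push down. By (c) we obtain a $\delta/2$-lc pair $(Z,B)$ with
$B$ big and $K_Z + B \sim_{\Q} A + H$.
\end{setup}

\begin{lemma} \label{mmp}
Let $(X,B)$ be a $\Q$-factorial $\epsilon$-lc pair with $B$ big. Suppose that $K_X + B$ is pseudo-effective and $K_X$ is not.
Let $t$ be the least number for which $K_X + tB$ is pseudo-effective.
Then $t$ is rational, and there are a birational contraction $X \dashrightarrow X'$ and an
$\epsilon$-fibration $\pi : (X', tB') \to (Z,A)$ with $\pi^*A \le K_X + tB$, where $B'$ is the image of $B$.
\end{lemma}

\begin{proof}
By \cite{BCHM}, $(X,tB)$ has a good minimal model. Its ample model $Z_0$ has smaller dimension, as $K_X + tB$ is not big.
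Since $B$ is big, the canonical divisor is not pseudo-effective over $Z_0$. So a $K$-MMP with scaling over $Z_0$ ends with a
Mori fibre space $X' \to Z$. Its steps are crepant for $K + tB$.
Finally, $t$ is rational because $K_{X'} + tB'$ vanishes on a curve in a fibre.
\end{proof}

\begin{lemma} \label{fibre}
There is a constant $C = C(n,\epsilon)$ such that, for every $n$-dimensional $\epsilon$-fibration
$\pi : (X,\Delta) \to (Z,A)$ and every pseudo-effective $\Q$-divisor $E$ on $Z$,
$$\vol(\Delta + \pi^*E) \le C \vol(A - K_Z + E).$$
\end{lemma}

\begin{proof}
By (a) we may assume that $k = \dim Z > 0$. By continuity we may assume that $E$, and hence $D := A - K_Z + E$, is big.
On a model of $Z$, choose $Q$ with $v_Q(D) \le 2\vol(D)$. Apply Lemma \ref{valuation} to a general $\Gamma$ and a general point $o \in \Gamma$.
We regard $o$ as a smooth point of $Z$, over which $\pi$ is flat with general fibre $F$.
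As $\pi$ is smooth at the generic point of $F$, the weights of $\nu$ define a monomial valuation $\widetilde\nu$ on $X$ with centre $F$.
It extends $\nu$ with ramification index one, and has the same discrepancy $\alpha$.

Let $G \sim_{\Q} \Delta + \pi^*E$ be effective, and put $\Xi = (1-\eta)\Delta + \eta G$.
By (a), we may apply (b) with $A' = A + \eta E$. Choose $Z'$ so that $\nu$ is given by a prime divisor $E_\nu$ on it.
The divisor of $\widetilde\nu$ has multiplicity one over $E_\nu$, and its coefficient in the crepant pullback of $\Xi$
is at least $\eta \widetilde\nu(G) - \alpha$. So $E_\nu$ has coefficient at least $\eta\widetilde\nu(G)$ in the effective divisor
$$K_{Z'/Z} + B_{Z'} \sim_{\Q} \mu^*(A - K_Z + \eta E) - M_{Z'}.$$
Hence $\mu^*D - \eta\widetilde\nu(G) E_\nu$ is pseudo-effective. It becomes big after adding any positive multiple of the
pullback of $Q$, so Lemma \ref{valuation}(1) gives
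$$\eta \, \widetilde\nu(G) \le D \cdot \Gamma.$$

Thus, for divisible $m$, no nonzero section of $m(\Delta + \pi^*E)$ lies in the ideal generated by $\{\nu > m D \cdot \Gamma/\eta\}$.
By flatness,
$$h^0(X, m(\Delta + \pi^*E)) \le \ell(m/\eta) \, h^0(F, m\Delta|_F).$$
Letting $m \to \infty$, we get $\vol(\Delta + \pi^*E) \le 2\binom{n}{k} \eta^{-k} \vol(-K_F) \vol(D)$.
\end{proof}

\begin{lemma} \label{base}
Let $\pi : (X,\Delta) \to (Z,A)$ be an $n$-dimensional $\epsilon$-fibration with $\tau(A) \le d$.
Then $\vol(2A - K_Z)$ is bounded above in terms of $n$, $\epsilon$ and $d$.
\end{lemma}

\begin{proof}
We use induction on $n$, and may assume that $k = \dim Z > 0$.
Take an ample $H$ so small that $\tau(A+H) \le d+1$, and let $(Z,B)$ be the $\delta/2$-lc pair of \ref{mori}.
Since $2A - K_Z \le K_Z + 2B$, it is enough to bound $\vol(K_Z + 2B)$.

If $K_Z + B/2$ is pseudo-effective, then $K_Z + 2B \le 3(K_Z + B)$, and the volume is at most $(3d+3)^k$.
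Otherwise Lemma \ref{mmp} gives $t \in (1/2, 1]$, a birational contraction $Z \dashrightarrow Z_1$, and a $\delta/2$-fibration
$\pi_1 : (Z_1, tB_1) \to (Z_2, A_2)$. We have $\tau(A_2) \le \tau(K_Z + B) \le d+1$.
The image of $K_Z + 2B$ on $Z_1$ is
$$\pi_1^*A_2 + (2-t)B_1 \le 3(tB_1 + \pi_1^*A_2).$$
Volumes do not decrease under birational contractions. So Lemma \ref{fibre} gives
$\vol(K_Z + 2B) \le 3^k C \vol(2A_2 - K_{Z_2})$, and the induction hypothesis applies because $k < n$.
\end{proof}

\begin{setup} {\bf Proof of Theorem \ref{ThC}}
\end{setup}

We argue by induction on $n$. All bounds and the constants $C_i$ depend only on $n$, $c$ and $d$.
We may assume that $X$ is smooth and carries $P$. Lemma \ref{chain} gives $\tau(P) \le nd$.
So $\ses(P)$ is bounded below, by \eqref{mink}. Fix a bounded integer $a \ge 2n/\ses(P)$.
Then $K_X + aP$ is pseudo-effective; otherwise \eqref{MM} would give a curve
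through a very general point with $P \cdot R < 2n/a \le \ses(P)$.
On the other hand, $K_X + P/d$ is not pseudo-effective, since the general member of a covering family of rational curves has
$K_X \cdot R \le -2$.

Choose a $1/2$-lc pair $(X,B)$ with $B \sim_{\Q} aP$, and apply Lemma \ref{mmp}.
We get a number $b \in [1/d, a]$ and a $1/2$-fibration $\pi : (X', \Delta) \to (Z,A)$, where
$\Delta$ is the image of a divisor in the class $bP$. As classes,
\begin{equation} \label{compare}
bP \le \Delta, \qquad \pi^*A \le K_X + bP;
\end{equation}
the first inequality follows from the negativity lemma, as $P$ is nef.

Suppose that $Z$ is a point. Then $X'$ is a $1/2$-lc Fano variety, and $\Delta \sim_{\Q} -K_{X'}$.
By \cite[Theorem 1.1]{Bi1}, a bounded multiple $H$ of $-K_{X'}$ is very ample, with $H^n$ bounded.
Since $P \le dH$, the number $H \cdot P^{n-1}$ is bounded. Now \eqref{siu} and $P^n \ge c$ give $H \le C_1P$.
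Take for $\varphi$ a non-constant ratio of two sections of $H$.

Suppose that $\dim Z > 0$, and put $D = 2A - K_Z$.
By \eqref{compare}, we have $\pi^*A \cdot R \le ad$ for every covering family of rational curves with $P \cdot R \le d$.
So $(X, P + \pi^*A)$ is $(1+a)d$-connected, and Lemma \ref{chain} gives
$$\tau(A) \le \tau(P + \pi^*A) \le n(1+a)d.$$
By Lemma \ref{base}, $\vol(D)$ is bounded above. Lemma \ref{fibre}, applied with $E = A$ and with $E = D$, yields
$$c/d^n \le \vol(\Delta + \pi^*A) \le C_2 \vol(D), \qquad \vol(\Delta + \pi^*D) \le C_2 \vol(2D) \le C_3.$$
By Fujita approximation there is a nef class $P_Z \le D$ on $Z$ with $\vol(P_Z) \ge \vol(D)/2$.
The first estimate bounds $\vol(P_Z)$ from below. The second gives $(bP + \pi^*P_Z)^n \le C_3$, so
$\pi^*P_Z \cdot P^{n-1}$ is bounded. By \eqref{siu} again,
$$\pi^*P_Z \le C_4 P.$$
Taking the images of the rational curves on $X$, we see that $(Z,P_Z)$ is $C_4d$-connected.
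By induction, some non-constant $\varphi \in \C(Z)$ has $[\varphi] \le C_5P_Z$.
Then $[\pi^*\varphi] \le C_4C_5P$. This proves Theorem \ref{ThC}.

\begin{setup} {\bf Proof of Theorem \ref{ThA} and Corollary \ref{CorA}}
\end{setup}

Now the constants depend only on $n$, $s$ and $\Lambda$. Let $q$ be the least integer greater than $s\Lambda$, and put
$$L := \sum_{k=0}^{l} q^{-k} \sum_{h \in S^k} h^*H.$$
This class is semiample and big. For $g \in S$,
$$g^*L \le qL + q^{-l} \sum_{h \in S^{l+1}} h^*H.$$
By \eqref{siu} and $q > s \, d_1(S)$, the last term is at most $H \le L$ when $l$ is large.
Fix such an $l$. Then $g^*L \le \kappa L$ with $\kappa = q+1$. We may assume that $X$ is smooth and carries $L$.

If $K_X$ were pseudo-effective, Theorem \ref{ThB} would apply to every positive rational multiple of $L$,
and would give $\vol(K_X) \ge c$. Then $S$ would generate a finite group \cite{KO}, and the product of the translates of any
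nonzero rational $n$-form would be an eigenform. So $K_X$ is not pseudo-effective.
Rescale $L$ so that $K_X + L$ is big and $K_X + L/2$ is not pseudo-effective.
Let $P$ be the positive part of $K_X + 2L$, as in \ref{positive}.
By Theorem \ref{ThB} and \eqref{isotropic},
$$P^n \ge c, \qquad g^*P \le 2\kappa P \quad (g \in S).$$

There is a covering family of curves $\Gamma$ with $(K_X + L/2) \cdot \Gamma < 0$. For these,
$P \cdot \Gamma \le (K_X + 2L) \cdot \Gamma \le -3K_X \cdot \Gamma$.
By \eqref{MM}, $X$ has a covering family of rational curves with $P \cdot R \le 6n$.
Lemma \ref{invariant}(3) shows that $(X,P)$ is $d$-connected, with $d = 6n(2\kappa)^n$.
Hence the maximal rationally connected quotient of $X$ is a point, which is assertion (1).
Moreover $P^n \le (nd)^n$, by Lemma \ref{chain}.

Theorem \ref{ThC} provides a non-constant $\varphi$ with $[\varphi] \le C_1P$.
Let $\mathbb{F}_j$ be the algebraic closure in $\C(X)$ of the field generated by the $h^*\varphi$, for words $h$ of length at most $j$.
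If $\mathbb{F}_j = \mathbb{F}_{j+1}$, this field is $S$-invariant, and so equals $\C(X)$ by primitivity.
Therefore $\mathbb{F}_{n-1} = \C(X)$. We get algebraically independent functions $\varphi_1, \dots, \varphi_n$ with
$$G := [\varphi_1] + \dots + [\varphi_n] \le C_2P.$$
On a higher model $X'$ they define a generically finite morphism $\psi : X' \to (\PP^1)^n$, with $G = \psi^*\OO(1)$ for the Segre polarization.
By Kawamata-Viehweg vanishing and Castelnuovo-Mumford regularity, $\psi_*\OO(K_{X'}) \otimes \OO(n+1)$ is globally generated.
So $|K_{X'} + (n+2)G|$ maps $X'$ birationally onto a non-degenerate $X_0 \subseteq \PP^N$.
The hyperplane class $H_0$ of $X_0$ satisfies
$$H_0 \le K_{X'} + (n+2)G \le C_3(K_{X'} + 2L).$$
Hence $H_0 \le C_3P$ by \eqref{maximal}, and $g^*H_0 \le 2\kappa C_3P$. It follows that
$$H_0^n \le (H_0 + g^*H_0)^n \le \big((1+2\kappa) \, C_3 \, nd\big)^n \qquad (g \in S).$$
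The first two numbers are the degrees of $X_0$ and of the graph of $g$. Since $N < n + \deg X_0$,
assertions (2) and (3) follow. The last sentence of Theorem \ref{ThA} follows from the existence of Chow varieties.

Finally, the divisor of an eigenform of a pseudo-automorphism $g$ is $g$-invariant, so its components are $g$-periodic.
Thus, if (1) of Corollary \ref{CorA} fails, then $g$ has no eigenform, and Theorem \ref{ThA} gives (2). \qed

\end{document}
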